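# Bounded degree and large motion force an asymmetric 2-colouring

Claude

*Autonomous unpublished manuscript*

**Abstract.** Babai asked whether there is a function $f$ such that every connected graph with maximum degree at most $d$ and motion greater than $f(d)$ has an asymmetric 2-colouring. We prove that there is, and that $f$ can be taken to be a polynomial. The result holds for finite and infinite graphs, and for colourings from arbitrary lists of size two. The proof does not use the classification of finite simple groups.

## 1. Introduction

A vertex colouring of a graph is *asymmetric*, or *distinguishing*, if no nonidentity automorphism preserves it. The *motion* of a graph is the least number of vertices moved by a nonidentity automorphism. It is $\infty$ if there is no such automorphism. The following question of Babai is recorded by Imrich, Kalinowski, Pilśniak and Woźniak [6].

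> **Question.** Is there a function $f$ such that every connected countable graph with maximum degree at most $d$ and motion greater than $f(d)$ has an asymmetric 2-colouring, with at most finitely many exceptions for each $d$?

### Previous results

- The Motion Lemma [3, 12] gives an asymmetric 2-colouring of a finite graph $X$ with motion at least $2\log_2|\mathrm{Aut}(X)|$. This threshold is not bounded in terms of $d$.
- Hüning, Imrich, Kloas, Schreiber and Tucker [5] settled the case $d=3$. Motion at least 3 suffices, except for the cube and the Petersen graph.
- For $d=4$, the question was answered for claw-free graphs in [6]. Lehner and Verret [10] determined the distinguishing numbers of finite 4-valent vertex-transitive graphs.
- For graphs of *infinite* motion, Lehner, Pilśniak and Stawiski showed that two colours suffice when $d\le5$ [8], and that $O(\sqrt d\log d)$ colours suffice in general [9]. Babai [1] then proved Tucker's Infinite Motion Conjecture: two colours suffice for every connected locally finite graph of infinite motion. His proof uses the classification of finite simple groups.
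- Lei, Wang and Zhao [11] recently extended Babai's theorem to lists. They also proved that the list and ordinary distinguishing numbers are equal for finite graphs, and differ by at most one for connected locally finite graphs.

To my knowledge, the question was open for every $d\ge4$, even for finite graphs.

### The new result

**Theorem 1.** *Let $d\ge3$. Let $X$ be a finite or infinite connected graph with maximum degree at most $d$ and motion at least $d^{222}$. For every assignment of lists of size two to its vertices, $X$ has an asymmetric colouring from these lists. In particular, $X$ has an asymmetric 2-colouring.*

This answers Babai's question for every $d$, with no exceptional graphs. It also gives a classification-free proof of the Infinite Motion Conjecture for all graphs of bounded degree. The exponent has not been optimised.

### Method

We start from the strategy that Kwaśny and Stawiski [7] use for edge colourings of regular graphs. They mark a root by an extremal palette, choosing smaller list entries there and larger entries elsewhere. They then work outwards, orbit by orbit, splitting the orbits of the current stabiliser so that these remain small.

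With two vertex colours, one cannot in general fix each orbit pointwise as it is reached. Instead, we split an orbit only when it exceeds a large threshold. This uses a sparse set of vertices and leaves a group $N$ with bounded orbits.

Two further arguments then eliminate $N$. A commutator argument deals with a normal subgroup $F$ that is nilpotent on every orbit. Large motion also forces every chief factor to recur on many orbits. This lets us reserve a second sparse set on which to deal with $N/F$.

## 2. Preliminaries

Logarithms have base 2. Fix $d\ge3$ and put
$$q=d^4,\qquad M=q^{10}=d^{40}.$$
For a set $S$ of vertices, $S^+$ is $S$ together with all its neighbours. We write $v^+=\{v\}^+$.

For a permutation group $G$, we write $G_A$ and $G_{(A)}$ for the setwise and pointwise stabilisers of a set $A$. If $S$ is invariant, $G^S$ is the permutation group induced on $S$. If $c$ is a colouring of an invariant set, $G_c$ is its stabiliser.

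All permutation domains are countable. A *compact permutation group* is a permutation group with finite orbits that is closed in the topology of pointwise convergence. It is a closed subgroup of a product of finite symmetric groups, and so is compact. Stabilisers of sets and colourings are closed. For finite graphs, all topological remarks can be ignored.

We use the Jordan–Hölder theorem for groups with operators, and the following standard facts about finite groups.

- A nontrivial normal subgroup of a primitive group is transitive.
- The centraliser of a transitive group is semiregular.
- A transitive group on at least two points has a fixed-point-free element.
- A minimal normal subgroup is a direct product of isomorphic simple groups.
- Call a direct product of nonabelian simple groups *semisimple*. Its normal subgroups are its subproducts. A subdirect product of finitely many semisimple groups is semisimple.

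The only other result we need is the following.

**Haxell's theorem [4].** *Suppose the vertices of a finite graph of maximum degree at most $\Delta$, where $\Delta\ge1$, are partitioned into parts of size at least $2\Delta$. Then some independent set contains one vertex from each part.*

By compactness, this also holds for infinite graphs when all the parts are finite.

Our first lemma is the minimum–maximum argument used in [7] for complete graphs. In this generality it is the two-colour case of [11, Theorem 1.1]. We include a proof.

**Lemma 2.** *Let $G$ be a compact permutation group, let $\Omega$ be an invariant set, and let $A\subseteq\Omega$. Give each $x\in\Omega$ a list of two integers $\alpha(x)<\beta(x)$. Then there is a colouring $c$ of $\Omega$ from these lists such that $G_c$ is contained in a conjugate of $G_A$.*

*Proof.* Enumerate the orbits in $\Omega$ as $O_1,O_2,\dots$. Choose $g\in G$ so that the sequence
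$$\Big(\sum_{x\in gA\cap O_i}\alpha(x)\Big)_{i\ge1}$$
is lexicographically least. Such a $g$ exists by compactness, since minimising the coordinates in turn gives nested nonempty closed subsets of $G$.

Put $B=gA$. Let $c=\alpha$ on $B$ and $c=\beta$ on $\Omega\setminus B$. For $h\in G_c$ and every $i$,
$$\sum_{x\in hB\cap O_i}\alpha(x)\le\sum_{x\in hB\cap O_i}c(x)=\sum_{x\in B\cap O_i}c(x)=\sum_{x\in B\cap O_i}\alpha(x).$$
By minimality, equality holds for every $i$. Hence $hB\cap O_i\subseteq B\cap O_i$. These finite sets have the same size, so $hB=B$. ∎

## 3. Splitting a large orbit

Call a finite group *restricted* if all its composition factors have order at most $(d+1)!$. The class of restricted groups is closed under subgroups, quotients and extensions.

**Lemma 3.** *Let $X$ be connected with maximum degree at most $d$. Suppose $H\le\mathrm{Aut}(X)$ preserves a nonempty set of at most $d+1$ vertices. Then every orbit $O$ of $H$ is finite, and $H^O$ is restricted.*

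*Proof.* Let $B_0$ be the given set, and put $B_{j+1}=B_j^+$. These sets are finite and invariant, and they exhaust the graph.

The group $H^{B_0}$ embeds in $\mathrm{Sym}(d+1)$. The group $H_{(B_j)}/H_{(B_{j+1})}$ embeds in a finite power of $\mathrm{Sym}(d)$, through its actions on the neighbourhoods of the vertices of $B_j$. Thus every $H^{B_j}$ is restricted. Each orbit lies in some $B_j$. ∎

**Lemma 4.** *If $Q$ is a restricted primitive group of degree $m\ge2$, then $1+\log|Q|\le2q\log^2m$.*

*Proof.* Let $S=T_1\times\dots\times T_k$ be a minimal normal subgroup, with each $T_i$ simple, possibly abelian. Then $S$ is transitive. Choose a minimal collection of factors with transitive product, say $T_1,\dots,T_j$.

The group $T_1\cdots T_i$ is normal in $S$, so its orbits have a common size $n_i$. Here $n_0=1$, and $n_{i-1}$ divides $n_i$. If $n_{i-1}=n_i$ for some $i\le j$, then $T_i$ could be omitted from the collection. Hence $2^j\le m$.

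The product $T_{j+1}\cdots T_k$ centralises a transitive group, so $2^{k-j}\le m$. Therefore $k\le2\log m$.

Since $\log((d+1)!)\le d(d+1)/2\le\frac23d^2$, we obtain
$$s:=\log|S|\le\tfrac43d^2\log m.$$
The group $S$ has a generating set of size at most $s$, so $|\mathrm{Aut}(S)|\le2^{s^2}$. Also $|C_Q(S)|\le m$. Thus
$$1+\log|Q|\le1+\log m+\tfrac{16}{9}q\log^2m\le2q\log^2m,$$
where the last step uses $q\ge81$. ∎

**Lemma 5.** *Let $P$ be a restricted transitive group on a set $\Omega$ of size $n\ge M$. There is a set $A\subseteq\Omega$ such that every orbit of $P_A$ has size at most $n/q$.*

*Proof.* Take a maximal chain of block systems, running from $\{\Omega\}$ to the partition into singletons. Let $\mathcal B$ be the first system with at least $q$ blocks. Its predecessor has blocks $C_1,\dots,C_k$, where $k<q$.

Each $C_i$ contains the same number $m$ of blocks of $\mathcal B$. By maximality of the chain, $P_{C_i}$ induces a primitive group $Q_i$ on these $m$ blocks. This group is restricted.

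*Case 1: $m\le q^4$.* There are fewer than $q^5$ blocks in $\mathcal B$, and each has at least $q^5$ points. Choose $A$ to meet these blocks in sets of pairwise different sizes. Then $P_A$ preserves every block, and each block has at most $n/q$ points.

*Case 2: $m>q^4$.* Here $m>2^{24}$, so $\sqrt m\ge4\log^2m$. Also $\sqrt m\ge q^2$. Lemma 4 gives
$$1+\log|Q_i|\le2q\log^2m\le\frac{m}{2q}.$$

Call a subset of the domain of $Q_i$ *good* if every element of its stabiliser in $Q_i$ moves at most $m/q$ points. A permutation moving more than $m/q$ points preserves at most $2^{m-m/(2q)}$ subsets. Hence at least $2^{m-1}$ subsets are good.

Every binomial coefficient $\binom mj$ is at most $2^m/\sqrt m$. So good subsets occur in at least $\sqrt m/2\ge q$ different sizes. Moreover, the stabiliser of a good subset has orbits of size at most $m/q$, since on each nontrivial orbit some element acts without fixed points.

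In each $C_i$ choose a good collection of blocks, using different sizes for different $i$. Let $A$ be the union of all the chosen blocks. Then $P_A$ preserves each $C_i$. Each of its orbits therefore meets at most $m/q$ blocks of $\mathcal B$, and these blocks have size $n/(km)$. ∎

## 4. Two criteria for a trivial set stabiliser

### Groups that are nilpotent on each orbit

The first step of the next proof, an asymmetric 3-colouring, appears for 2-groups in [2, Section 7]. Related results on set stabilisers in solvable groups are in [1, 13].

**Lemma 6.** *Let $P$ be a transitive nilpotent permutation group on a finite set $\Omega$. There is a set $A\subseteq\Omega$ such that $P_A$ is abelian and $P_A\cap Z(P)=1$.*

*Proof.* Assume $|\Omega|>1$, and choose $z\in Z(P)$ of prime order $p$. The cycles of $z$ all have length $p$ and form a block system $\mathcal B$. Let $K$ be the kernel of the action on $\mathcal B$. On each block, every element of $K$ acts as a power of $z$. So $K$ is abelian, and an element of $K$ that fixes a point in every block is trivial.

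We first show, by induction on the degree, that every finite transitive nilpotent group has a colouring by $\mathbb Z/3\mathbb Z$ with trivial stabiliser. Degree one is clear. Let $\chi$ be such a colouring for $P^{\mathcal B}$. In each block $B$, give one point the colour $\chi(B)$ and all the others the colour $\chi(B)+1$. The set of colours on $B$ determines $\chi(B)$. A colour-preserving element therefore lies in $K$ and fixes a point in each block, so it is trivial.

Now take $\chi:\mathcal B\to\{0,1,2\}$ with trivial stabiliser in $P^{\mathcal B}$. Rename the colours so that the value 1 occurs. Choose $A$ with $|A\cap B|=\chi(B)$ for every block $B$. Then $P_A\le K$, so $P_A$ is abelian. Also $P_A$ fixes a point. Since $Z(P)$ is semiregular, $P_A\cap Z(P)=1$. ∎

**Lemma 7.** *Let $F\le\mathrm{Sym}(V)$ have finite orbits and induce a nilpotent group on each orbit. Let*
$$V=R\sqcup E_1\sqcup\dots\sqcup E_k\qquad(k\ge1)$$
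*be a decomposition into invariant sets. Suppose that, for each $s$, no nonidentity element of $F$ has its support inside $R\cup E_s$. Then $F_A=1$ for some $A\subseteq V\setminus R$.*

*Proof.* Put $F_0=F$. For $s=1,\dots,k$, apply Lemma 6 to $F_{s-1}^O$ for each orbit $O\subseteq E_s$ of $F_{s-1}$. Let $A_s\subseteq E_s$ be the union of the resulting sets, and put $F_s=(F_{s-1})_{A_s}$. Then:

1. $F_s$ induces an abelian group on $E_s$.
2. If $h\in F_s$ acts nontrivially on $E_s$, then some $g\in F_{s-1}$ does not commute with $h$.

With $A=\bigcup_sA_s$, we have $F_A=F_k$. Suppose $1\ne h\in F_k$. By hypothesis, $h$ is not supported inside $R$. Let $s$ be the largest index for which $h$ acts nontrivially on $E_s$. By property 2, there is $g\in F_{s-1}$ with $[g,h]\ne1$.

For $j<s$, both $g$ and $h$ lie in $F_j$, so $[g,h]$ is trivial on $E_j$ by property 1. For $j>s$, the commutator is trivial on $E_j$ because $h$ is. Thus $[g,h]$ is supported inside $R\cup E_s$, a contradiction. ∎

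### Groups whose small quotients are visible many times

The next lemma is an elementary special case of [1, Theorem 1.3].

**Lemma 8.** *Let $P$ be a semisimple permutation group on a finite set $\Omega$. Let $\pi:P\to T$ be a homomorphism onto a nontrivial group. Then $\pi(P_A)\ne T$ for some $A\subseteq\Omega$.*

*Proof.* After passing to a simple quotient of $T$, we may assume that $T$ is a simple direct factor of $P$ and that $\pi$ is the projection. Choose $x\in\Omega$ and $t\in T$ with $tx\ne x$. If $\pi(P_x)\ne T$, take $A=\{x\}$.

Otherwise, $T_x=T\cap P_x$ is normalised by $P_x$, and hence by $\pi(P_x)=T$. Thus $T_x=1$. If $g\in P$ fixes both $x$ and $tx$, then $t^{-1}gtg^{-1}\in T_x$, so $\pi(g)$ centralises $t$.

Take $A=\{x,tx\}$. Then $\pi(P_A)$ has a subgroup of index at most two that centralises $t$. As $T$ is nonabelian simple, $\pi(P_A)\ne T$. ∎

**Lemma 9.** *Let $H$ be a compact permutation group and let $\ell\ge0$ be an integer. Let $(\varphi_i)_{i\in I}$ be homomorphisms defined on $H$ with*
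$$|\varphi_i(H)|\le2^\ell,\qquad\bigcap_i\ker\varphi_i=1.$$
*Suppose there are pairwise disjoint finite invariant sets $\Omega_{i,j}$, for $i\in I$ and $1\le j\le2\ell$, such that $H_{(\Omega_{i,j})}\le\ker\varphi_i$. Then $H_A=1$ for some $A\subseteq\bigcup_{i,j}\Omega_{i,j}$.*

*Proof.* We use induction on $\ell$. If $\ell=0$, then $H=1$. Let $\ell\ge1$. The hypotheses imply that each $\varphi_i$ is continuous. We lower the bound on the images to $2^{\ell-1}$ in two rounds.

*Round 1.* Put $Q_i=\varphi_i(H)$. Let $U_i$ be a nontrivial abelian normal subgroup of $Q_i$ if one exists, and let $U_i=1$ otherwise. The group $K=\bigcap_i\varphi_i^{-1}(U_i)$ embeds in $\prod_iU_i$, so it is abelian.

Let $A_1$ consist of one point from each $K$-orbit in $\bigcup_i\Omega_{i,2\ell}$. An element of $K_{A_1}$ fixes the chosen points. Since $K$ is abelian, it fixes their $K$-orbits pointwise. It therefore lies in every $\ker\varphi_i$, and so $K_{A_1}=1$.

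Replace $H$ by $H_{A_1}$, and replace each $\varphi_i$ by its composite with $Q_i\to Q_i/U_i$. All the hypotheses still hold. Call $i$ *large* if its new image has order greater than $2^{\ell-1}$. For a large index, $U_i$ was trivial and the image has not changed. So that image has no nontrivial abelian normal subgroup.

*Round 2.* We reuse the notation for the new group and maps. Put $Q_i=\varphi_i(H)$. For large $i$, let $U_i$ be a minimal normal subgroup of $Q_i$; it is semisimple. For all other $i$, put $U_i=1$. The group $K=\bigcap_i\varphi_i^{-1}(U_i)$ is closed and normal in $H$. Hence each $\varphi_i(K)$ is either $1$ or $U_i$.

We claim that $K^\Omega$ is semisimple for every finite invariant set $\Omega$. The closed subgroups $K\cap\ker\varphi_i$ have trivial intersection. By compactness, the intersection of finitely many of them lies in the open subgroup $K_{(\Omega)}$. So $K^\Omega$ is a quotient of a subdirect product of finitely many semisimple groups. This proves the claim.

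The map $\varphi_i|_K$ factors through the action on $\Omega_{i,2\ell-1}$. Whenever $\varphi_i(K)\ne1$, Lemma 8 therefore gives $B_i\subseteq\Omega_{i,2\ell-1}$ with $\varphi_i(K_{B_i})\ne U_i$. Let $A_2$ be the union of these sets, and put $H'=H_{A_2}$ and $K'=K\cap H'$. Define homomorphisms $\psi_i$ on $H'$ as follows.

- If $\varphi_i(K')=1$, let $\psi_i$ be $\varphi_i$ followed by $Q_i\to Q_i/U_i$.
- If $\varphi_i(K')\ne1$, let $\psi_i=\varphi_i|_{H'}$.

In the second case, $\varphi_i(K')$ is a nontrivial proper subgroup of $U_i$ that is normal in $\varphi_i(H')$. Minimality of $U_i$ then forces $\varphi_i(H')\ne Q_i$. In both cases, $|\psi_i(H')|\le2^{\ell-1}$.

An element of $\bigcap_i\ker\psi_i$ lies in $K'$. In either case it then lies in $\ker\varphi_i$, so it is trivial. Also $H'\cap\ker\varphi_i\le\ker\psi_i$ for every $i$.

The induction hypothesis now applies to $H'$, the maps $\psi_i$, and the sets $\Omega_{i,j}$ with $j\le2\ell-2$. It gives a set $A_3$ with $H'_{A_3}=1$. The sets $A_1,A_2,A_3$ lie in disjoint sets that are invariant under the original group. Their union therefore has trivial stabiliser in that group. ∎

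## 5. Automorphism groups with bounded orbits

From now on, $X$ satisfies the hypotheses of Theorem 1 and has vertex set $V$. In this section, $N$ is a closed subgroup of $\mathrm{Aut}(X)$ whose orbits have size at most $M$.

The *orbit graph* $\Gamma$ has the $N$-orbits as its *nodes*. Two distinct nodes are adjacent if an edge of $X$ joins them. If $O$ and $O'$ are adjacent, then every vertex of $O$ has a neighbour in $O'$. So $\Gamma$ has maximum degree at most $d$.

For a set $\mathcal D$ of nodes, let $\partial\mathcal D$ be the set of nodes outside $\mathcal D$ that have a neighbour in $\mathcal D$. The motion hypothesis is used only through the following lemma.

**Lemma 10.** *Suppose $g\in N$ acts trivially on every node of $\partial\mathcal D$ and nontrivially on some node of $\mathcal D$. Then $|\mathcal D|\ge d^{182}$.*

*Proof.* Let $g'$ agree with $g$ on $\bigcup\mathcal D$ and be the identity elsewhere. This permutation agrees with $g$ on both ends of every edge meeting $\bigcup\mathcal D$, and it fixes all other edges. The same holds for the inverses. So $g'$ is a nonidentity automorphism of $X$, and $M|\mathcal D|\ge d^{222}$. ∎

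Call a set $\mathcal R$ of nodes *$t$-clustered*, where $t\ge1$, if every component of $\Gamma[\mathcal R]$ has at most $t$ nodes. Two distinct nodes outside $\mathcal R$ *conflict* if they are adjacent, or if they have neighbours in the same component of $\Gamma[\mathcal R]$.

**Lemma 11.** *Let $\mathcal R$ be $t$-clustered.*

1. *Each node outside $\mathcal R$ conflicts with fewer than $d^2t$ nodes.*
2. *A connected set with exactly $s<\infty$ nodes outside $\mathcal R$ has at most $\max\{t,\,sd^2t\}$ nodes.*
3. *If $\mathcal I$ is a conflict-free set of nodes outside $\mathcal R$, then $\mathcal R\cup\mathcal I$ is $d^2t$-clustered.*

*Proof.* A component of $\Gamma[\mathcal R]$ has at most $dt$ outside neighbours. So each neighbour of a given node outside $\mathcal R$ accounts for at most $dt-1$ of its conflicts. This proves (1).

For (2), the case $s=0$ is clear. If $s\ge1$, the set is covered by its $s$ outside nodes and the components of $\Gamma[\mathcal R]$ adjacent to them. It therefore has at most $s(1+dt)\le sd^2t$ nodes.

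For (3), each component of $\Gamma[\mathcal R\cup\mathcal I]$ contains at most one node of $\mathcal I$, because a closest pair of such nodes would conflict. Now apply (2). ∎

**Proposition 12.** *If $\mathcal R$ is $d^{43}$-clustered, then $N_A=1$ for some $A\subseteq V\setminus\bigcup\mathcal R$.*

*Proof.* We may assume $N\ne1$. Put $\ell=d^{45}$, so that
$$\log(M!)\le40d^{40}\log d\le\ell.$$

**Step 1: types.** For a finite invariant set $S\subseteq V$, let $N$ act on $N^S$ by conjugation. The composition factors of this group with operators are the chief factors of $N^S$. Let $\mathcal T(S)$ be the set of kernels of the actions of $N$ on these factors.

By the Jordan–Hölder theorem, $\mathcal T(S)$ does not depend on the chief series chosen, and
$$N_{(S)}\le N_{(S')}\ \Longrightarrow\ \mathcal T(S')\subseteq\mathcal T(S),\tag{1}$$
$$\mathcal T(S\cup S')\subseteq\mathcal T(S)\cup\mathcal T(S').\tag{2}$$
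For (1), note that $N^{S'}$ is a quotient of $N^S$. For (2), note that the kernel of $N^{S\cup S'}\to N^S$ is $N$-isomorphic to a normal subgroup of $N^{S'}$.

Say that a node $O$ *has type* $C$ if $C\in\mathcal T(O)$. Each node has at most $\ell$ types. If $O$ has type $C$, then
$$N_{(O)}\le C\trianglelefteq N,\qquad |N/C|\le M!\le2^\ell.\tag{3}$$

Let $\mathcal T$ be the set of all types of all nodes, and put $F=\bigcap_{C\in\mathcal T}C$. For each node $O$, the group $F^O$ centralises every factor of a chief series of $N^O$. Intersecting that series with $F^O$ gives a central series of $F^O$. Hence $F$ induces a nilpotent group on each of its orbits.

**Step 2: every type occurs often.** Let $O$ have type $C$. Consider the subgraph of $\Gamma$ induced by the nodes of type $C$, and let $\mathcal D$ be its component containing $O$. We claim that $|\mathcal D|\ge d^{182}$.

Suppose not. Then $S=\bigcup\partial\mathcal D$ is finite, and Lemma 10 gives $N_{(S)}\le N_{(O)}$. By (1) and (2),
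$$C\in\mathcal T(S)\subseteq\bigcup_{O'\in\partial\mathcal D}\mathcal T(O').$$
This contradicts the choice of $\mathcal D$ as a component.

Lemma 11(2), with $t=d^{43}$, now shows that at least $d^{137}$ nodes outside $\mathcal R$ have type $C$.

**Step 3: reserving orbits for each type.** For every pair $(C,j)$ with $C\in\mathcal T$ and $1\le j\le2\ell$, form a part consisting of $d^{137}$ triples $(C,j,O)$, where $O\notin\mathcal R$ has type $C$. Join two distinct triples if their nodes are equal or conflict.

Each node appears in at most $2\ell^2$ triples. By Lemma 11(1), this auxiliary graph has maximum degree at most
$$2\ell^2d^{45}=2d^{135}.$$
Since $d^{137}\ge4d^{135}$, Haxell's theorem applies. We obtain distinct, pairwise nonconflicting nodes $\Omega_{C,j}\notin\mathcal R$, where $\Omega_{C,j}$ has type $C$.

Let $\mathcal R'$ be $\mathcal R$ together with these nodes. By Lemma 11(3), it is $d^{45}$-clustered.

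**Step 4: eliminating $F$.** The conflict graph relative to $\mathcal R'$ has bounded degree. Greedy colouring therefore partitions the nodes outside $\mathcal R'$ into finitely many conflict-free classes $\mathcal E_1,\dots,\mathcal E_k$, where $k\ge1$ and empty classes are allowed.

Each set $\mathcal R'\cup\mathcal E_s$ is $d^{47}$-clustered. Applying Lemma 10 to its components shows that no nonidentity element of $N$ is supported inside its union. So Lemma 7 applies to $F$, with $R=\bigcup\mathcal R'$ and $E_s=\bigcup\mathcal E_s$. It gives $A_1\subseteq V\setminus\bigcup\mathcal R'$ with $F_{A_1}=1$.

**Step 5: eliminating the rest.** Put $H=N_{A_1}$. This is a compact permutation group with $H\cap F=1$. Thus the maps $H\to N/C$, for $C\in\mathcal T$, have trivial common kernel.

By (3), Lemma 9 applies to these maps and the sets $\Omega_{C,j}$. It gives $A_2\subseteq\bigcup_{C,j}\Omega_{C,j}$ with $H_{A_2}=1$. The sets $A_1$ and $A_2$ lie in disjoint $N$-invariant subsets of $V\setminus\bigcup\mathcal R$. Hence $N_{A_1\cup A_2}=H_{A_2}=1$. ∎

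## 6. Proof of Theorem 1

Since $V$ is countable, we may identify the colours with positive integers. Write the list of $v$ as $\{\alpha(v),\beta(v)\}$, where $\alpha(v)<\beta(v)$. We construct a colouring $c$ in four stages.

**Stage 1: the root.** Put
$$w(v)=\sum_{u\in v^+}\alpha(u),$$
and choose a vertex $r$ that minimises $w$. Let $Y_0=r^+$, and set $c=\alpha$ on $Y_0$. Let $H_0$ be the setwise stabiliser of $Y_0$ in $\mathrm{Aut}(X)$. By Lemma 3, it is a compact permutation group. Distance from $Y_0$ is constant on each of its orbits.

**Stage 2: keeping the orbits bounded.** We use the following observation. If two orbits $O,O'$ of a subgroup of $H_0$ are joined by an edge, then every vertex of $O'$ has a neighbour in $O$, and so $|O'|\le d|O|$.

Suppose $H_{i-1}$ has been defined. If all its orbits have size at most $M$, stop. Otherwise, among its orbits of size greater than $M$, choose one, $Y_i$, that is closest to $Y_0$.

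The orbit $Y_i$ lies outside $Y_0$. It is therefore adjacent to a closer orbit, which has size at most $M$. Thus
$$M<|Y_i|\le dM.$$
By Lemmas 3, 5 and 2, we can define $c$ on $Y_i$ from the lists so that the stabiliser $H_i$ of $c|_{Y_i}$ in $H_{i-1}$ has orbits of size at most $dM/q=M/d^3$ on $Y_i$.

The same bound holds for $H_0$ on $Y_0$. By the observation, every vertex within distance three of $Y_i$ has an $H_i$-orbit of size at most $M$. No such vertex can belong to a later $Y_j$. Consequently
$$\operatorname{dist}(Y_i,Y_j)\ge4\qquad(i\ne j).\tag{4}$$
In particular, no vertex is coloured twice.

Put $N=\bigcap_iH_i$. This is a closed subgroup of $\mathrm{Aut}(X)$, and we claim that its orbits have size at most $M$. Suppose the $N$-orbit of a vertex $v$ were larger. Then the process would never stop, and every $Y_i$ would lie within distance $\operatorname{dist}(v,Y_0)$ of $Y_0$. This would place infinitely many disjoint nonempty sets inside a finite set.

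**Stage 3: protecting the root.** Let $\Gamma$ be the orbit graph of $N$. The sets $Y_i^+$, for $i\ge0$, are $N$-invariant. By (4), they are pairwise disjoint and no edge joins two of them. Each has at most $(d+1)dM\le d^{43}$ vertices.

Let $\mathcal R_0$ be the set of nodes contained in $\bigcup_iY_i^+$. Among the nodes that are neither in $\mathcal R_0$ nor adjacent to it, choose a maximal independent set $\mathcal W$. Then $\mathcal R=\mathcal R_0\cup\mathcal W$ is $d^{43}$-clustered, and every node outside $\mathcal R$ has a neighbour in $\mathcal R$.

Put
$$W=\Big(\bigcup\mathcal R\Big)\setminus\bigcup_iY_i,$$
and set $c=\beta$ on $W$. Note that $Y_i^+\setminus Y_i\subseteq W$ for every $i$. We claim that
$$v^+\cap W=\varnothing\quad\Longrightarrow\quad v^+\subseteq Y_0.\tag{5}$$
There are four cases.

- If $v\in Y_0$, then $v^+\subseteq Y_0\cup W$, which gives (5).
- If $v\in Y_i$ with $i\ge1$, then $v$ has a neighbour closer to $Y_0$. That neighbour lies in $Y_i^+\setminus Y_i$, so $v^+$ meets $W$.
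- If $v\in W$, then $v^+$ meets $W$.
- If $v\notin\bigcup\mathcal R$, then $v$ has a neighbour in $\bigcup\mathcal R$. This neighbour lies in no $Y_i$, because $v$ lies in no $Y_i^+$. So $v^+$ meets $W$.

**Stage 4: the remaining vertices.** The uncoloured vertices form the $N$-invariant set $V'=V\setminus\bigcup\mathcal R$. By Proposition 12, some subset of $V'$ has trivial stabiliser in $N$. By Lemma 2, we can define $c$ on $V'$ from the lists so that $c|_{V'}$ has trivial stabiliser in $N$.

**The colouring is asymmetric.** Let $g\in\mathrm{Aut}(X)$ preserve $c$. Then $g$ preserves the set
$$Z=\Big\{v\in V:\ \sum_{u\in v^+}c(u)=w(r)\Big\}.$$
This set contains $r$. If $v\in Z$, then minimality of $w(r)$ forces $c=\alpha$ throughout $v^+$. Hence $v^+\cap W=\varnothing$, and (5) gives $v^+\subseteq Y_0$. It follows that $Z^+=Y_0$, so $g\in H_0$.

If $g\in H_{i-1}$, then $g$ preserves the orbit $Y_i$ and its colouring, so $g\in H_i$. By induction, $g\in N$. Finally, $g$ preserves $c|_{V'}$, and so $g=1$. ∎

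## 7. The size of the threshold

The threshold must grow with $d$, even if finitely many exceptions are allowed. For $d\ge4$, put $t=\lceil\log(d-1)\rceil-1$. Attach to one central vertex $d-1$ paths with $t$ vertices each, and one further path of any greater length.

This tree has maximum degree $d$ and motion $2t$. Since $2^t<d-1$, every 2-colouring colours two of the short paths alike, and so is not asymmetric.

The best function in Babai's question therefore satisfies
$$2\log_2d-O(1)\le f(d)\le d^{222}.$$
Its exact order of growth is not determined here.
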